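# Heegaard genus and bridge number are NP-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that deciding whether a triangulated closed orientable 3-manifold has Heegaard genus at most $g$ is NP-complete. The same holds for deciding whether a link has bridge number at most $b$. We also prove that an irreducible 3-manifold with $t$ tetrahedra has at most $2^{\mathrm{poly}(t+g)}$ Heegaard splittings of genus $g$, up to homeomorphism.

## 1. Introduction

Rubinstein and Stocking [St] showed that strongly irreducible Heegaard surfaces can be made almost normal, and Wilson [Wi] proved an analogue for bridge surfaces. A main purpose of such theorems is to compute Heegaard genus and bridge number. The obstacle is that they give no bound on the size of the surface. The best previous results known to me are these.

* Heegaard genus is computable, by Johannson [Jo] for Haken manifolds, Lackenby [L1] for simple manifolds with boundary, and Li [Li2] for closed atoroidal manifolds. It is NP-hard, by Bachman, Derby-Talbot and Sedgwick [BDS]. Membership in NP was known for recognising the 3-sphere [Iv, Sc] and elliptic manifolds [LS], but not for Heegaard genus in general.
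* Bridge number is computable for hyperbolic knots, by Coward [Co].
* Johannson [Jo] and Li [Li1] proved Waldhausen's conjecture that there are finitely many splittings of each genus up to homeomorphism. Colding and Gabai [CoG] made this effective for non-Haken hyperbolic manifolds.

Throughout, 3-manifolds are compact and orientable, and triangulations are simplicial. The manifold $M$ is connected and has no boundary spheres. Given a partition $\partial M=\partial_-M\sqcup\partial_+M$, a *splitting* is a decomposition $M=V\cup_FW$ into compression bodies with $\partial_-V=\partial_-M$ and $\partial_-W=\partial_+M$.

**Theorem A.** *The following problem is in NP. Given a triangulated 3-manifold $M$ that is closed or irreducible, a partition of $\partial M$, and an integer $g$, is there a splitting of genus at most $g$? Hence, by [BDS], Heegaard genus is NP-complete.*

**Theorem B.** *Deciding whether a link in $S^3$, given by a diagram, has bridge number at most $b$ is NP-complete.*

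In particular, the Heegaard genus of every closed 3-manifold, and the bridge number and tunnel number of every knot, can be computed in polynomial space. The hardness in Theorem B uses links with many components. For knots I prove only membership in NP.

**Theorem C.** *There is a polynomial $p$ such that an irreducible $M$ with $t$ tetrahedra has at most $2^{p(t+g)}$ splittings of genus $g$, up to homeomorphisms fixing $\partial M$.*

The main tool is the following bound, which requires no hypothesis on essential or normal tori. The *weight* of a surface is its number of intersections with the 1-skeleton.

**Theorem D.** *Let $X$ be an irreducible 3-manifold with at most $n$ tetrahedra. Let $A$ be a properly embedded surface, possibly disconnected or one-sided, whose components are $\pi_1$-injective and are not spheres. Suppose that $\dim H_*(A;\mathbb Z/2)\le n$, and that $\partial A$ is normal and meets each edge at most once. Then some homeomorphism of $X$ fixing $\partial X$ takes $A$ to a normal surface of weight $2^{O(n^2)}$.*

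Heegaard surfaces are compressible, so Theorem D does not apply to them directly. However, each side of an almost normal surface is the union of a part of polynomial size and an $I$-bundle. After some cutting along discs, the zero sections of these bundles are incompressible in the complement of the small parts. We apply Theorem D to those zero sections.

## 2. Quoted results

A splitting is *trivial* if one side is a product. It is *strongly irreducible* if both sides have compressing discs, and any two on opposite sides intersect.

**(Q1) Thin position** [ST; L1, §3; BDS, §2]. Let $S\subset M$ be a closed, transversely oriented surface whose dual graph has no directed cycle. Suppose each complementary piece has a splitting $F_i$ separating its incoming boundary from its outgoing boundary, where $\partial_-M$ is incoming and $\partial_+M$ is outgoing. These amalgamate to a splitting $F$ of $M$, unique up to isotopy, with
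$$\chi(F)=\sum\chi(F_i)-\chi(S).$$
If $M\ne S^3$ is irreducible, every unstabilised splitting of genus $g$ arises in this way, with $S$ incompressible and free of spheres, and each $F_i$ trivial or strongly irreducible. Each $F_i$ has genus at most $g$, and $S$ consists of $O(g)$ levels, each of total genus at most $g$.

**(Q2) Haken, Casson–Gordon** [CG]. A manifold with a strongly irreducible splitting is irreducible and has incompressible boundary. Heegaard genus is additive under connected sum.

**(Q3) Rubinstein–Stocking** [St; L1, Theorem 4.1]. In a triangulated irreducible 3-manifold, a strongly irreducible Heegaard surface is isotopic to an almost normal surface.

**(Q4) Small normal surfaces.** With $t$ tetrahedra, fundamental normal surfaces have coordinates at most $t2^{7t+2}$ [HLP, Lemma 6.1]. By [JT, Theorems 5.2 and 6.2], a closed manifold has a normal sphere system of weight $2^{O(t)}$ decomposing it into irreducible summands. Likewise, an irreducible manifold has a normal disc system of weight $2^{O(t)}$ cutting it into pieces with incompressible boundary. Both systems may be taken to have $O(t)$ components.

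**(Q5) Cutting** [AHT; L2, Theorem 9.3; HH, §2]. From the coordinates of a normal surface $A$, one can compute the topology of its components, and which component contains a given point, in time polynomial in $t$ and the logarithm of the weight. In time polynomial in these and $\dim H_*(A;\mathbb Z/2)$, one can triangulate the manifold cut along $A$, keeping track of its boundary components.

**(Q6) Recognition.** Recognising $S^3$ is in NP [Iv, Sc]. So is recognising products (surface)$\times I$ [L2, Theorem 12.1; see also HH, Theorem 3.6]. Consequently compression bodies can be certified: cut along the discs of (Q4) and certify the resulting balls and products.

**(Q7) Arcs on surfaces** [GHR]. Let $\alpha$ and $\beta$ be systems of $m$ and $k$ disjoint proper arcs, with distinct endpoints, in a compact and possibly non-orientable surface $\Sigma$. If $\Sigma-\beta$ is connected, there is a homeomorphism $\phi$ fixing $\partial\Sigma$ with $|\phi(\alpha)\cap\beta|\le m(3^k-1)$.

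**(Q8) Annuli** [Su, Lemma 6]. A strongly irreducible Heegaard surface can be isotoped to meet a given system of disjoint essential annuli in curves essential in both.

## 3. Proof of Theorem D

Steps 1 and 2 adapt the exchange arguments of Jaco and Oertel [JO]. Step 3 was suggested by the rerouting argument for string graphs in [SS].

Replace $A$ by an image of least weight under homeomorphisms fixing $\partial X$. We use the following fact repeatedly.

$(*)$ *If $D\subset\operatorname{int}A$ and $D'\subset X$ are discs with $D'\cap A=\partial D'=\partial D$, then replacing $D$ by $D'$ is achieved by an isotopy fixing $\partial X$.*

Indeed, $D\cup D'$ bounds a ball. The ball contains no component of $A-D$, since each such component meets $\partial X$ or contains a loop essential in $X$.

The usual normalisation moves do not increase weight. They never move $\partial A$, since no boundary edge is met twice. So we may assume that $A$ is normal.

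Let $\mathcal N$ be the fibred neighbourhood of the branched surface obtained by identifying parallel normal discs of $A$ [FO]. Its interval fibres are transverse to $A$. It meets each edge in at most one fibre. It meets each face in a thickened train track, with one branch for each arc type and with the branches merging near the edges. Normal summands of $A$ can be placed in $\mathcal N$ transverse to the fibres, and normal sum is the cut-and-paste that preserves transversality.

The fibre segments joining consecutive sheets of $A$ form an $I$-bundle $P$. It is disjoint from $\partial X$ and has $O(n)$ vertical boundary annuli.

A *vertical annulus* is an embedded annulus in the interior of $\mathcal N$, made of fibre segments, with boundary on $A$. We take it in general position, so it misses the 1-skeleton. If it meets the 2-skeleton, consider its fibre there that is nearest to an edge, measured along the train track. This gives:

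$(\dagger)$ *The sheets of $A$ crossing that fibre run in parallel from it to the edge without meeting the annulus again.*

### Step 1. Inessential vertical annuli

*Let a vertical annulus in $P$ have null-homotopic boundary curves $c_0,c_1$. Then the discs $D_0,D_1\subset A$ that they bound have equal weight, and they leave the annulus on the same side.*

If $D_0\subset D_1$, then $\mathrm{wt}(D_0)\le \mathrm{wt}(D_1)$. Otherwise, use $(*)$ to replace $D_0$ by the annulus together with a parallel copy of $D_1$. Minimality gives the same inequality. By symmetry the weights are equal.

If the annulus lies in one tetrahedron, the statement about sides is clear. Otherwise, suppose the discs leave on opposite sides. Cut $A$ along $c_0\cup c_1$ and insert a copy of the annulus on each side. If the discs are disjoint, this exchanges them, and the result is isotopic to $A$ by two applications of $(*)$. If they are nested, the result is a torus together with a surface isotopic to $A$.

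The total weight is unchanged. By $(\dagger)$, the result contains an arc in a face with both ends on one edge. Pushing this arc across the edge, or discarding the torus if the arc lies in it, contradicts minimality.

### Step 2. Large weight gives a tall essential annulus

*There is a constant $c$ such that, if $r\ge2$ and $\mathrm{wt}(A)>r2^{cn^2}$, then some vertical annulus meets $A$ in $r$ curves essential in $X$.*

Write $A$ as a sum of fundamental surfaces. By (Q4) there are $2^{O(n^2)}$ of these, each of weight $2^{O(n)}$. At most $6n$ summands have boundary. So, for suitable $c$, some closed summand occurs at least $2r$ times. Its double $T$ is two-sided, and $A=A'+rT$.

Place $A'$ and $T$ transversely in $\mathcal N$, and form the sum using $r$ close parallel copies of $T$. A *patch* is a component of $T$ minus a neighbourhood of $A'\cap T$. Each patch has $r$ consecutive parallel copies in $A$. If a patch contains a simple closed curve essential in $X$, we are done.

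Suppose no patch does. Each curve $\gamma$ of $A'\cap T$ has $r$ copies in $A$ on each side of $A'$. Since $r\geq2$, some copy on one side is joined to a copy on the other by an annulus of weight zero. By Step 1, all these copies bound discs in $A$ of one weight $a(\gamma)$, extending in the same direction across $\gamma$.

As $A$ has no sphere components, each patch has exactly one *outer* boundary curve, whose disc contains the copy of the patch. The weight of the patch is $a(\text{outer curve})$ minus the sum of $a$ over its other boundary curves. Each $\gamma$ is outer on exactly one side. Summing over patches gives $\mathrm{wt}(T)=0$, a contradiction.

### Step 3. Essential vertical annuli are not tall

*If a vertical annulus meets $A$ in $r$ curves essential in $X$, then $r\le 2^{O(n^2)}$.*

Thicken the annulus to a solid torus $U_0=S^1\times[0,r+1]\times[-1,1]$ that misses the 1-skeleton and meets $A$ in the annuli $S^1\times\{i\}\times[-1,1]$, for $1\le i\le r$. Call their $2r$ boundary circles *ends*. Call the annuli in $\partial U_0$ between consecutive ends on the same side *gaps*.

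A component of the closure of $A-U_0$ is *ordinary* if it is an annulus joining two ends, with the following exceptions. We exclude the components containing an end at height $1$ or $r$. We also exclude one annulus from each torus or Klein bottle of $A$ that meets $U_0$.

No component with an end is a disc. An Euler characteristic count therefore shows that the number $e$ of ends of non-ordinary components is $O(n)$.

Call a gap *good* if the adjacent component of $P-U_0$ is a product between two ordinary annuli. A gap that is not good has one of three types.

1. It is adjacent to a non-ordinary component. There are $O(n)$ of these.
2. It lies between ordinary annuli, and its bundle component contains a vertical boundary annulus of $P$. There are $O(n)$ such bundle components, and each has at most two gaps.
3. Its bundle component is the twisted $I$-bundle over a Möbius band. Join these Möbius bands in consecutive pairs along $\partial U_0$ to obtain disjoint Klein bottles. These are independent in $H_2(X;\mathbb Z/2)$, so there are $O(n)$ of them.

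Thus the good gaps assemble the ordinary annuli into $k=O(n)$ stacks, each of the form annulus $\times\,I$. Let the stacks contain $n_1\le\dots\le n_k$ annuli. The 1-skeleton meets each stack in $I$-fibres, so the annuli within a stack have equal weight. Put
$$m_j=e/2+n_1+\dots+n_{j-1},$$
so that $m_{k+1}=r$. We claim that
$$n_j\le 3^km_j\quad\text{for every }j. \tag{1}$$

By $(\dagger)$, all $r$ ends on one side of $U_0$ belong to components of positive weight. If the stacks $j,\dots,k$ all have weight zero, they use none of these ends. Then $n_j\le r\le 2m_j$, and (1) holds.

Otherwise, let $U$ be the union of $U_0$ and the slightly thickened stacks $j,\dots,k$. This is a circle bundle over a surface $\Sigma$ consisting of a disc with at most $k$ bands. The surface $A\cap U$ is the preimage of a system $\alpha$ of $m_j$ arcs. There are no closed curves, because of the annuli we excluded.

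By (Q7), there is a homeomorphism $\phi$ fixing $\partial\Sigma$ such that $\phi(\alpha)$ runs over the bands fewer than $3^km_j$ times in total. Since $U$ is orientable and $\partial\Sigma\ne\emptyset$, we have
$$U\cong(\widetilde\Sigma\times S^1)/(\mathbb Z/2),$$
where $\widetilde\Sigma$ is the orientation cover and $\mathbb Z/2$ acts on $S^1$ by reflection. So $\phi$ lifts to a homeomorphism of $U$ fixing $\partial U$. Extend it to $X$ by the identity.

If (1) failed, this homeomorphism would decrease the number of annuli in each of the stacks $j,\dots,k$. One of them has positive weight, so the weight of $A$ would decrease. This proves (1).

Hence $m_{j+1}\le(3^k+1)m_j$, and $r\le(3^k+1)^ke=2^{O(n^2)}$. Together with Step 2, this proves Theorem D. ∎

## 4. Certifying strongly irreducible splittings

Write $\widehat Y$ for a 3-manifold $Y$ with its boundary spheres capped by balls.

### 4.1. Presentations and moves

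A *presentation* of an oriented 3-manifold is a decomposition $Y=G\cup B$, where $B$ is an $I$-bundle over a compact surface and $G$ is a compact submanifold meeting $B$ exactly in its vertical boundary annuli. The components of the horizontal boundary of $B$ are its *faces*. Their boundary circles are *cusps*.

The *blueprint* of the presentation consists of:

* an oriented triangulation of $G$, with the annuli as subcomplexes;
* the list of faces, each with its Euler characteristic and its cusps.

For connected $Y$, the blueprint determines $Y$ up to a homeomorphism that is the identity on $G$ and a bundle map on $B$. For a product component, the faces and the orientation determine the gluing. For a twisted component, the remaining ambiguity is absorbed by homeomorphisms of the non-orientable base that reverse boundary circles. A triangulation of $Y$ can be built in time polynomial in the size of $G$ and the absolute Euler characteristics.

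A cusp is *active* if the base of its component of $B$ is not a disc. The presentation is *reduced* if every active cusp is essential in $\partial Y$.

Suppose the presentation is not reduced. Let $G^+$ be the union of $G$ and the components of $B$ over discs. Choose an innermost disc $\delta\subset\partial Y$ bounded by an active cusp, and let $R$ be the vertical boundary annulus containing that cusp.

The disc $\delta$ lies on the $G$ side of the cusp, since otherwise it would be a disc face. Hence $\delta\cup R$ is a disc in $\partial G^+$. Push its interior slightly into $G^+$. This gives a properly embedded disc $\Delta\subset Y$, bounded by the other cusp of $R$.

A **move** cuts $Y$ along $\Delta$. The thin ball between $\Delta$ and $\delta\cup R$ stays attached to $B$ along $R$. We call it a *plug* and extend the $I$-bundle structure over it.

On the blueprint, a move deletes $R$ from the list of annuli and caps the corresponding boundary circle of the base. It changes $G$ only by trimming part of a collar. So the number of moves needed to reach a reduced presentation is at most the number of annuli. The discs used are disjoint, and they are bounded by original cusps.

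### 4.2. Reducing the two sides

Let $M\ne S^3$ be irreducible with $t$ tetrahedra, and let $M=V\cup_FW$ be strongly irreducible of genus $g$. From now on "polynomial" means polynomial in $t+g$. By (Q3), assume that $F$ is almost normal.

Thicken the simplices to handles, and cut the handles along $F$ into *cells*. A *product cell* is one lying between two consecutive parallel discs of $F$. All but $O(t)$ cells are product cells.

The product cells form $I$-bundles $B_V\subset V$ and $B_W\subset W$, the parallelity bundles of [L2]. Let $G_V$ and $G_W$ be the unions of the other cells. These contain $\partial M$, and we have presentations of $V$ and $W$.

Consider reducing both presentations by moves, discarding ball components whenever they appear. There are two cases.

**Case 1: every disc used has inessential boundary in $F$.** Each move then merely cuts off a ball. Let $V'$ and $W'$ be the results, and put $W_1=W$.

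**Case 2: some disc has essential boundary in $F$.** After exchanging the names of the sides, assume it lies in $V$. Let $V'$ be the result of reducing $V$. It is a possibly empty union of compression bodies, none of them a ball.

Return to the original presentation of $W$, and transfer to $G_W$ every cell of $W$ that meets $G_V$. This transfers polynomially many cells. Now $G_W\cap F$ contains a neighbourhood in $F$ of every cusp of $V$.

Let $W_1$ be the union of $W$ and the neighbourhoods of the discs used in $V$. These neighbourhoods are 2-handles attached to $G_W$. Regarding them as $I$-bundles over discs gives a presentation of $W_1$. Adding the discarded balls gives $\widehat W_1=\overline{M-V'}$.

The surface $F$ is a Heegaard surface of $\widehat W_1$. It compresses there on both sides, so it is strongly irreducible. By (Q2), $\widehat W_1$ is irreducible and has incompressible boundary. Therefore each move on $W_1$ cuts off a punctured 3-sphere. Reduce $W_1$, discarding these pieces, and call the result $W'$.

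In both cases, shrink $V'$ and $W'$ slightly away from each other. We obtain reduced presentations
$$V'=G_V'\cup B_V',\qquad W'=G_W'\cup B_W'$$
with the following properties.

**(a)** $\widehat W_1$ is obtained from $W'$ by adding balls and a collar. The closure of $M-(V'\cup W')$ is a disjoint union of balls and the product $\partial_+V'\times I$.

**(b)** The blueprints of $W,W_1,V',W'$ have polynomial size and polynomially bounded Euler characteristics. Indeed, $G_V$ and $G_W$ consist of polynomially many cells, each of polynomial complexity. The faces are discs, or subsurfaces of $F$ with some boundary circles capped.

**(c)** After a small isotopy, $G_V'$, $G_W'$ and their annuli are subcomplexes of a subdivision $\mathcal T_1$ of polynomial size. To see this, subdivide along the boundaries of the cells in $G_V\cup G_W$ only. Up to trimming collars, $G_V'$ and $G_W'$ are unions of components of $G_V$ and $G_W$. We also arrange that the cores of the annuli are normal curves meeting each edge at most once.

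Let $X$ be the closure of $M-(G_V'\cup G_W')$. Let $A=A_V\cup A_W$ be the zero section of $B_V'\cup B_W'$.

**Lemma 1.** *$X$ is irreducible, and the components of $A$ are $\pi_1$-injective and are not spheres.*

*Proof.* Suppose a component of $A$ is a sphere or a projective plane. Its bundle is then a whole component of $V'$ or $W'$ with spherical boundary, so it is $W'$, and $M=\widehat{W'}$. A sphere would give $M=S^3$, which is excluded. A projective plane gives $X=M=\mathbb{RP}^3$, and the lemma holds.

Otherwise, the faces cut $X$ into the $I$-bundles and the balls and product of (a). All these pieces are irreducible. A face is $\pi_1$-injective in its $I$-bundle. A face that is not a disc has only essential boundary curves, because the presentations are reduced. So it is also $\pi_1$-injective in the product on its other side.

Hence the faces are incompressible in $X$. It follows that $X$ is irreducible and that the fundamental group of each piece injects. ∎

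Apply Theorem D to each component of $X$, and extend the homeomorphism by the identity to $M$. After replacing $F$ by its image, we have:

**(d)** $A_W$ is normal in $\mathcal T_1$, and its coordinates have polynomially many digits.

### 4.3. The certificate

The certificate consists of the following data.

1. The blueprint of $W$, with a certificate that it is a compression body whose positive boundary has genus $g$.
2. Disjoint annuli in $G_W\cap\partial_+W$, along which 2-handles are attached to form $W_1$.
3. The moves leading from $W_1$ to $W'$, with certificates that each one splits off a punctured 3-sphere.
4. The subdivision $\mathcal T_1$, the subcomplex $G_W'$, and the normal coordinates of $A_W$.
5. Certificates that the closure $Z$ of $M-(G_W'\cup N(A_W))$ is a disjoint union of compression bodies, balls allowed, with negative boundary $\partial_-M$ and positive boundary the frontier of $Z$.

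By (a)–(d), such a certificate exists and has polynomial size.

The verifier checks items 1–3 using blueprints and (Q6). To check that $\mathcal T_1$ triangulates $M$, it suffices to certify that each original simplex is replaced by a triangulated ball with the appropriate boundary, again by (Q6). Using (Q5), the verifier checks that $G_W'\cup N(A_W)$ has the blueprint of $W'$ and meets $\partial M$ in $\partial_-W=\partial_+M$. Finally it triangulates $Z$ by (Q5) and checks item 5 by (Q6). All this takes polynomial time.

Conversely, suppose a certificate is accepted. Items 1 and 2 give a genus $g$ splitting of $\widehat W_1$, with $\partial_-W$ on one side and the rest of the boundary on the other. By item 3 the same holds for $\widehat{W'}$. By items 4 and 5, $M$ is obtained from $\widehat{W'}$ by gluing compression bodies, along their positive boundaries, to that remaining boundary. Gluing compression bodies in this way to the negative boundary of a compression body gives a compression body. So $M$ has a splitting of genus $g$ with the required partition.

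## 5. Proofs of Theorems A and C

**Proof of Theorem A.** Every partition admits a splitting of genus $O(t)$, so we may assume $g=O(t)$.

If $M$ is closed, guess the sphere system of (Q4), cut by (Q5), and cap off. By (Q2), the genus of $M$ is the sum of the genera of the pieces and the first Betti number of the dual graph. Copies of $S^3$ are certified by (Q6). So it suffices to treat irreducible $M\ne S^3$.

Apply (Q1) to a splitting of minimal genus. By Theorem D, after a homeomorphism, $S$ is normal with coordinates of polynomial bit size. The certificate records $S$ and its transverse orientation. The verifier triangulates the pieces by (Q5), and these triangulations have polynomial size.

A piece with a trivial splitting is a compression body and is certified by (Q6). Every other piece is certified by §4.3. The verifier then checks acyclicity and the Euler characteristic formula of (Q1). Amalgamation shows that an accepted certificate is correct. ∎

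**Proof of Theorem C.** Stabilisation is unique, and splittings of $S^3$ are standard by Waldhausen's theorem. So it suffices to count unstabilised splittings of genus at most $g$ when $M\neq S^3$.

As above, there are exponentially many choices of the transversely oriented surface $S$, up to homeomorphism. Trivial splittings and amalgamations are unique. It remains to show that a certificate from §4.3 arises from at most two strongly irreducible splittings, up to isotopy, once they have been moved to satisfy (d).

Items 1–3 define a model of $\widehat W_1$, containing models of $F$ and $W'$. The actual surface is the image of the model $F$ under an embedding $\psi:\widehat W_1\to M$. This embedding is prescribed on $G_W'$ and takes $B_W'$ to $N(A_W)$ by a bundle map.

By an isotopy, we may also prescribe $\psi$ on the components of $B_W'$ over discs, and on the plugs in its other components. Here we use that embeddings of finitely many discs in a connected surface are determined up to isotopy by their orientations. Those orientations are forced when the base is orientable with boundary, and are immaterial when it is non-orientable. There are two choices when the base is closed and orientable, in which case the bundle is all of $W'$.

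The rest of $B_W'$ is a union of components of $B_W$. So two embeddings with the same prescribed values differ on $W'$ by a bundle homeomorphism of $B_W$ fixing its vertical boundary. This extends to a homeomorphism of $\widehat W_1$ preserving $F$. By (a), an embedding of $\widehat W_1$ is determined up to isotopy by its restriction to $W'$. So the two images of $F$ are isotopic. ∎

## 6. Bridge number is in NP

We reduce bridge number to Theorem A. Cutting a splitting along annuli is in the spirit of Baker [Ba]. The count in Lemma 2 is related to the net extent calculation in [HT].

A handle decomposition of $S^3$, with handles attached in any order of indices, is *adapted* to a link $L$ if each handle is either disjoint from $L$ or *marked*. A marked 0- or 3-handle meets $L$ in one unknotted arc. A marked 1-handle meets $L$ in its core, and a marked 2-handle meets $L$ in its cocore.

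**Lemma 2.** *Suppose an adapted decomposition has a marked 3-handle, and all its level surfaces are unions of spheres. If it has $p$ marked 0-handles and $q$ marked 1-handles, then $b(L)\le p-q$.*

*Proof.* Consider a tangle with $n$ arcs and possibly some circles. Let $\mu$ be its least number of interior maxima when it is drawn in a lower half-space with its endpoints on the boundary plane. Such a drawing has $\mu+n$ minima.

We can move any one endpoint to the bottom of the picture, leaving $\mu$ maxima and $\mu+n-1$ minima. To do so, follow its strand down to the first minimum and pull that minimum below everything else. Then straighten the initial segment by a level-preserving isotopy, and delete a neighbourhood of that segment from the half-space.

The level spheres cut $S^3$ into a tree of pieces. There is a ball for each 0- or 3-handle, and a thrice-punctured 3-sphere for each 1- or 2-handle. Root the tree at a marked 3-handle.

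For each sphere, consider the tangle on the side away from the root. Let $\kappa$ be the number of marked 0-handles minus the number of marked 1-handles on that side. We claim that
$$\mu+n\le\kappa\ \text{ if that side is locally below the sphere},\qquad \mu\le\kappa\ \text{ otherwise}. \tag{2}$$

This holds at the leaves. Consider the piece for a 1- or 2-handle, with one sphere $S_0$ on one side and two spheres $S_1,S_2$ on the other. Let $\varepsilon$ be $1$ if the handle is marked and $0$ if not. Then $n_0=n_1+n_2-\varepsilon$.

If the root lies beyond $S_0$, then
$$\mu_0\le\mu_1+\mu_2.$$
For $\varepsilon=0$, draw the two tangles side by side. For $\varepsilon=1$, move the relevant endpoint of one tangle to the bottom, and place that tangle above the matching endpoint of the other.

If the root lies beyond $S_2$, then
$$\mu_2\le\mu_0+\mu_1+n_1-\varepsilon.$$
Here we turn the tangle of $S_1$ upside down and place it on that of $S_0$, after first moving the relevant endpoint if $\varepsilon=1$.

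The four cases of the induction are as follows.

| Handle | Root beyond | Conclusion |
|---|---|---|
| index 1 | $S_0$ | $\mu_0+n_0\le\kappa_1+\kappa_2-\varepsilon=\kappa_0$ |
| index 1 | $S_2$ | $\mu_2\le\kappa_0+\kappa_1-\varepsilon=\kappa_2$ |
| index 2 | $S_0$ | $\mu_0\le\kappa_1+\kappa_2=\kappa_0$ |
| index 2 | $S_2$ | $\mu_2+n_2\le\kappa_0+\kappa_1=\kappa_2$ |

This proves (2). At the root it gives $b(L)\le\mu+1\le p-q$. ∎

Let $C$ be a union of $b$ meridian circles of $L$, with at least one around each component. Let $Y_C$ be the exterior of $L\cup C$. Take $\partial_-Y_C$ to be the tori around $C$, and $\partial_+Y_C$ the tori around $L$.

**Proposition 3.** *A non-split link $L$ has $b(L)\le b$ if and only if some $Y_C$ has a splitting of genus at most $b$.*

*Proof.* Suppose $L$ has a position with $b$ bridges. The exterior of the lower tangle is a handlebody whose spine consists of $b$ meridians $C$ joined by a tree. The complement in the link exterior of a neighbourhood of this spine is a collar of $\partial N(L)$ with $b-1$ one-handles attached. This gives the required splitting.

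Conversely, suppose $Y=Y_C$ has such a splitting. Its genus is exactly $b$ and is minimal, since $\partial_-Y$ consists of $b$ tori. The manifold $Y$ is irreducible and has incompressible boundary. Let $Q$ be the $b$ disjoint annuli joining the tori around $C$ to meridians on $\partial N(L)$.

Apply (Q1), minimise $|Q\cap S|$, and apply (Q8). Then $Q$ meets each compression body in incompressible annuli, each with a boundary circle on the positive boundary.

For such annuli in a compression body, at least one of the following holds:

* there is a compressing disc disjoint from the annuli;
* some annulus is parallel into the positive boundary;
* the compression body is a ball, or a product in which the annuli are vertical.

Indeed, suppose a compressing disc meets the annuli minimally but is not disjoint from them. An outermost arc boundary-compresses an annulus to a disc disjoint from all the annuli. That disc must be inessential, so the annulus is boundary parallel. If there is no compressing disc, the statement is the standard description of annuli in a product.

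Repeatedly cut along such discs and remove outermost parallel annuli. Reading this process in the appropriate direction in each compression body, we build $Y$ from a collar of $\partial_-Y$ up to a collar of $\partial_+Y$ by three kinds of step:

1. attach a handle disjoint from $Q$;
2. push an annulus of the frontier across $Q$, creating a new annulus of intersection with $Q$;
3. push across $Q$ so as to merge two annuli of intersection, which is the reverse of step 2 for the complement.

There are $b$ annuli of intersection at both the start and the finish. So steps 2 and 3 occur equally often, say $z$ times each. If step 1 uses $h_i$ handles of index $i$, the formula in (Q1) gives $h_1-h_0=b-1$.

Now $N(L)\cup N(Q)\cup N(C)$ is a regular neighbourhood of $L$, and every frontier meets its boundary in meridians. Replace the parts of the frontiers inside this neighbourhood by meridian discs. This gives an adapted handle decomposition of $S^3$, as follows.

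The initial collar becomes $b$ marked 0-handles, and the final collar becomes $b$ marked 3-handles. Each step 2 gives a marked 2-handle on the near side of $Q$ and a marked 0-handle on the far side. Dually, each step 3 gives a marked 1-handle and a marked 3-handle.

In total there are $b+z+h_0$ zero-handles and $z+h_1=b+z+h_0-1$ one-handles. Since $S^3$ is connected, every 1-handle must join two different components. Hence all level surfaces are unions of spheres. Lemma 2 gives $b(L)\le(b+z)-z=b$. ∎

Given a diagram, we may assume that $b$ is at most its number of crossings plus its number of components. Bridge number is additive under split union. A splitting of a link into two sublinks is certified by a fundamental normal sphere [HLP], and we may repeat this on the subdiagrams.

For each non-split sublink, guess how many circles of $C$ surround each component. Triangulate $Y_C$ in polynomial time as in [HLP], and apply Theorem A and Proposition 3. Acceptance is correct even if a guessed sublink is in fact split, because Heegaard genus is additive and each summand has genus at least its number of circles of $C$. So bridge number is in NP.

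## 7. Bridge number is NP-hard

Whitehead doubling was used for other hardness results in [MRST]. We reduce from vertex cover for planar graphs, which is NP-complete [GJS]. Write $\mathrm{vc}$ for the size of a smallest vertex cover.

Subdivide each edge of a planar graph $\Gamma$ twice, obtaining $\Gamma'$. Then
$$\mathrm{vc}(\Gamma')=\mathrm{vc}(\Gamma)+|E(\Gamma)|.$$
Choose a disc in the plane for each vertex of $\Gamma'$, so that adjacent discs overlap in a bigon and other pairs are disjoint. Make the boundary circles into a link by the following rule: travelling anticlockwise, each circle enters a neighbouring disc by an undercrossing and leaves by an overcrossing.

Let $L$ be obtained by Whitehead doubling every component. Its diagram can be constructed in polynomial time. We claim that
$$b(L)=|V(\Gamma')|+\mathrm{vc}(\Gamma'). \tag{3}$$

**Lower bound.** The sublink corresponding to an edge of $\Gamma'$ is a Hopf link with both components doubled. Its exterior consists of two Whitehead link exteriors glued along a torus, so it contains an essential torus. Two-bridge link exteriors contain no essential tori [Me]. Hence, in any bridge position of $L$, the components with at least two maxima form a vertex cover.

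**Upper bound.** Take a minimum vertex cover $K$ of $\Gamma$. Write each subdivided edge as $x,u,v,y$ with $x\in K$. Adding all the vertices $v$ to $K$ gives a minimum cover $K'$ of $\Gamma'$.

Assign a height to each edge of $\Gamma'$ as follows, using disjoint ranges of heights at different original vertices.

* At an original vertex in $K$, the incident edges have increasing heights in anticlockwise order.
* At an original vertex outside $K$, the incident edges have equal heights.
* The edge $uv$ has the same height as $xu$.

At every vertex outside $K'$, the incident heights are now equal. Place its circle horizontally at that height.

At every vertex in $K'$, the heights are distinct and increase anticlockwise from a suitable starting edge. Embed its circle with one maximum, so that it ascends through the height of each incident edge while passing along the corresponding bigon. Every edge has an endpoint in $K'$, so these embeddings realise the prescribed crossings.

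Each horizontal circle surrounds a bundle of monotone strands. Its double can be drawn with one maximum while those strands remain monotone. To see this, note that the Whitehead link is a two-bridge link with interchangeable components. It therefore has a four-plat diagram with an uncrossed outer strand in the axis component. Opening the axis along that strand makes it monotone. Replace the axis by the bundle; a change of framing only adds full twists to the bundle.

Every other circle has a double with two maxima, obtained by placing the clasp at the top. The total number of maxima is $|V(\Gamma')|+|K'|$. This proves (3) and completes the proof of Theorem B. ∎

## References

[AHT] I. Agol, J. Hass, W. Thurston, *The computational complexity of knot genus and spanning area*, Trans. AMS 358 (2006).

[Ba] K. Baker, *The Morse–Novikov number of knots under connected sum and cabling*, J. Topol. 14 (2021).

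[BDS] D. Bachman, R. Derby-Talbot, E. Sedgwick, *Computing Heegaard genus is NP-hard*, arXiv:1606.01553.

[CG] A. Casson, C. Gordon, *Reducing Heegaard splittings*, Topology Appl. 27 (1987).

[Co] A. Coward, *Algorithmically detecting the bridge number of hyperbolic knots*, arXiv:0710.1262.

[CoG] T. Colding, D. Gabai, *Effective finiteness of irreducible Heegaard splittings of non-Haken 3-manifolds*, Duke Math. J. 167 (2018).

[FO] W. Floyd, U. Oertel, *Incompressible surfaces via branched surfaces*, Topology 23 (1984).

[GHR] J. Geelen, T. Huynh, R. B. Richter, *Explicit bounds for graph minors*, arXiv:1305.1451.

[GJS] M. Garey, D. Johnson, L. Stockmeyer, *Some simplified NP-complete graph problems*, Theoret. Comput. Sci. 1 (1976).

[HH] R. Haraway, N. Hoffman, *On the complexity of cusped non-hyperbolicity*, arXiv:1907.01675.

[HLP] J. Hass, J. Lagarias, N. Pippenger, *The computational complexity of knot and link problems*, J. ACM 46 (1999).

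[HT] Q. He, S. Taylor, *Links, bridge number, and width trees*, arXiv:2005.12388.

[Iv] S. Ivanov, *The computational complexity of basic decision problems in 3-dimensional topology*, Geom. Dedicata 131 (2008).

[JO] W. Jaco, U. Oertel, *An algorithm to decide if a 3-manifold is a Haken manifold*, Topology 23 (1984).

[Jo] K. Johannson, *Topology and Combinatorics of 3-Manifolds*, Lecture Notes in Math. 1599 (1995).

[JT] W. Jaco, J. Tollefson, *Algorithms for the complete decomposition of a closed 3-manifold*, Illinois J. Math. 39 (1995).

[L1] M. Lackenby, *An algorithm to determine the Heegaard genus of simple 3-manifolds*, Algebr. Geom. Topol. 8 (2008).

[L2] M. Lackenby, *The efficient certification of knottedness and Thurston norm*, Adv. Math. 387 (2021).

[Li1] T. Li, *Heegaard surfaces and measured laminations, I: the Waldhausen conjecture*, Invent. Math. 167 (2007).

[Li2] T. Li, *An algorithm to determine the Heegaard genus of a 3-manifold*, Geom. Topol. 15 (2011).

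[LS] M. Lackenby, S. Schleimer, *Recognising elliptic manifolds*, arXiv:2205.08802.

[Me] W. Menasco, *Closed incompressible surfaces in alternating knot and link complements*, Topology 23 (1984).

[MRST] A. de Mesmay, Y. Rieck, E. Sedgwick, M. Tancer, *The unbearable hardness of unknotting*, arXiv:1810.03502.

[Sc] S. Schleimer, *Sphere recognition lies in NP*, arXiv:math/0407047.

[SS] M. Schaefer, D. Štefankovič, *Decidability of string graphs*, J. Comput. System Sci. 68 (2004).

[ST] M. Scharlemann, A. Thompson, *Thin position for 3-manifolds*, Contemp. Math. 164 (1994).

[St] M. Stocking, *Almost normal surfaces in 3-manifolds*, Trans. AMS 352 (2000).

[Su] J. Schultens, *Additivity of tunnel number for small knots*, Comment. Math. Helv. 75 (2000).

[Wi] R. Wilson, *Meridional almost normal surfaces in knot complements*, arXiv:0709.3534.
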